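\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}[Lemma]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newenvironment{Proof}[1][Proof]{\par\noindent{\bf #1}:\,}{\hfill$\Box$\par\medskip}

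\begin{document}
\title{Absolutely continuous spectrum and regular approximations for singular
Sturm-Liouville problems of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the largest multiplicity of absolutely continuous spectrum which a
Sturm-Liouville operator of order $2n$ can have when its lower order
coefficients form a bounded, ergodic, non-deterministic process. It is $0$ if
$n$ is a power of two, and otherwise it is $2n/q$, where $q$ is the least odd
prime factor of $n$. Thus Kotani's theorem is true in the orders
$2,4,8,\ldots$ and false in every other even order. The powers of two are also
exactly the orders in which interval truncation always recovers the
Titchmarsh-Weyl matrix of such an operator on the real axis.
\end{abstract}

\section{Introduction}

In 1993, Bailey, Everitt, Weidmann and Zettl \cite{BEWZ} established the sense
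in which a singular second order Sturm-Liouville problem is approximated by
regular problems on truncated intervals. Brown, Greenberg and Marletta
\cite{BGM} did the same for fourth order problems; see also Stolz and Weidmann
\cite{SW}. These results are strongest for isolated eigenvalues. For the
essential spectrum, as is pointed out in \cite[Section 6]{BGM}, one needs the
spectral function or the Titchmarsh-Weyl matrix. With bounded coefficients,
truncation always yields this matrix at non-real points. On the real axis, where
eigenvalue codes work, it does so precisely where there is no absolutely
continuous spectrum (Lemma \ref{lem:measure}). One therefore wants to know which
coefficients can produce such spectrum.

For second order equations with stationary coefficients the basic answer was
found by Kotani \cite{Kotani} in 1984: the coefficients must be deterministic,
meaning that their values for $x<0$ determine those for $x>0$. Kotani and Simon
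\cite{KS} treated systems, but obtained determinism only when the absolutely
continuous spectrum has the greatest possible multiplicity. What happens at
smaller multiplicity is the Kotani-Simon problem; see \cite{GJY} and
\cite[Problem 3]{Damanik}. Ge, Jitomirskaya and You \cite{GJY,GJY2} have
developed a Kotani theory for partially hyperbolic difference operators. The
recent matrix version \cite{Acharya} of Remling's theorem \cite{Remling} again
assumes full multiplicity. For a scalar equation of order $2n\geq 4$ this
assumption is very restrictive: the operator $(-1)^ny^{(2n)}$ on the line has
multiplicity $2$, and not $2n$.

We solve the determinism problem for real scalar equations in normal form, with
all $n$ coefficients allowed to vary. No smoothness, independence, mixing or
hyperbolicity is assumed. The answer depends on the prime factors of the order.
Put
\begin{equation}\label{eq:dn}
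d(n)=\begin{cases}0&\text{if $n$ is a power of two,}\\
n/q&\text{if $q$ is the least odd prime factor of $n$.}\end{cases}
\end{equation}
Our main result, Theorem \ref{thm:main}, says that {\em absolutely continuous
spectrum of multiplicity greater than $2d(n)$ on the line forces the
coefficients to be deterministic, and this threshold is sharp for every $n$}.
In particular, a non-deterministic fourth order operator
$y''''-(p_1y')'+p_0y$ has no absolutely continuous spectrum at all, whereas a
sixth order operator may have some. We also show that a non-deterministic
operator with any absolutely continuous spectrum has purely absolutely
continuous spectrum at high energies. Theorem \ref{thm:trunc} gives the
consequences for regular approximations. When $n$ is a power of two, Dirichlet
truncations converge exponentially fast at almost every real $\lam$. For every
other $n$ there is an example in which no choice of endpoints and boundary
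conditions gives convergence.

Sections \ref{sec:ode}--\ref{sec:large} are preparatory, and largely adapt
known methods. The new step is in Section \ref{sec:coupling}. For large $z$ the
solutions are labelled by the vertices of a regular $2n$-gon, and we join two
vertices if a change in the future of the coefficients can mix the corresponding
solutions. We prove that the resulting graph has all the symmetries of the
polygon and splits it into regular $m$-gons. The cases $m=1$, $m$ even and $m$
odd are then treated in turn. The use of algebraic groups, and of invariant
objects determined by the past, is in the spirit of Goldsheid and Margulis
\cite{GM} and of Ledrappier \cite{Ledrappier}. A related parity effect, for
Dirac operators with independent disorder, was proved by Sadel and Schulz-Baldes
\cite{SSB}.

\section{ODE theory for the problem of order $2n$}\label{sec:ode}

\subsection{The equation and its Titchmarsh-Weyl matrices}

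Fix $n\geq1$ and $K>0$. Let $\Omega$ be the set of measurable functions
$\om=(p_0,\ldots,p_{n-1}):\R\to[-K,K]^n$, with the weak-$*$ topology of
$L^\infty$. It is compact and metrizable, and the shifts
$\theta_t\om=\om(\cdot+t)$ act on it continuously. We consider the equation
\begin{equation}\label{eq:ode}
\ell_\om y:=(-1)^ny^{(2n)}+\sum_{j=0}^{n-1}(-1)^j(p_jy^{(j)})^{(j)}=zy .
\end{equation}
The leading coefficient and the weight are $1$. Some such normalisation is
needed, since a random change of variable can make even constant coefficients
non-deterministic. The {\bf quasi-derivatives} are $y^{[j]}=y^{(j)}$ for
$0\leq j\leq n$ and
\[ y^{[n+j]}=(y^{[n+j-1]})'+(-1)^jp_{n-j}y^{(n-j)},\qquad 1\leq j\leq n, \]
and $\ell_\om y$ means $(-1)^ny^{[2n]}$. The {\bf data} of $y$ at a point are
the column $\xi=(u,v)\in\C^{2n}$, where
\[ u_j=y^{[j]},\qquad v_j=(-1)^{n-1-j}y^{[2n-1-j]},\qquad 0\leq j<n . \]
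Let $\Phi(x)=\Phi(x,\om,z)$ take the data of a solution at $0$ to its data at
$x$. This matrix is entire in $z$, real for real $z$ and continuous in $\om$,
and
\[ \Phi^TJ\Phi=J,\qquad J=\begin{pmatrix}0&-I\\ I&0\end{pmatrix}. \]
We write $\g$ for the symplectic Lie algebra $\{X: JX=(JX)^T\}$. The {\bf flux}
$\im(u^*v)$ of a solution satisfies
\begin{equation}\label{eq:flux}
\frac{d}{dx}\im(u^*v)=-\im z\,|y|^2 .
\end{equation}

We recall some standard facts \cite{Weidmann,GT}. As the coefficients are
bounded, both endpoints $\pm\infty$ are of lim-$n$ type, and $\ell_\om$ has a
unique self-adjoint realisation $L_\om$ in $L^2(\R)$. For $\im z>0$, the data
at $0$ of the solutions which are square integrable at $\pm\infty$ form the
space
\[ E_\pm=\{(u,\pm M_\pm u):u\in\C^n\}, \]
and the flux of these solutions tends to zero at that endpoint. The matrices
$M_\pm(\om,z)$ are symmetric Herglotz functions of $z$, with
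$\Gamma_\pm:=\im M_\pm>0$. Put
\[ G=-(M_++M_-)^{-1},\qquad Y=\begin{pmatrix}I\\-M_-\end{pmatrix}. \]
The projection onto $E_+$ along $E_-$ is
\begin{equation}\label{eq:P}
P=\begin{pmatrix}I\\M_+\end{pmatrix}GY^TJ
 =\left(YG-\begin{pmatrix}0\\I\end{pmatrix}\right)Y^TJ .
\end{equation}
We set $Q=2P-I\in\g$ and $\cG=\frac12QJ^{-1}$. Then $\cG$ is a symmetric
Herglotz function, and its measure is the spectral matrix measure of $L_\om$.

For real $\lam$, symbols such as $M_\pm(\lam)$ denote non-tangential boundary
values, which exist almost everywhere. A polynomial in the entries of Herglotz
matrices is a function of bounded type. Its boundary values are therefore
non-zero almost everywhere, unless it vanishes identically. In particular
$M_+(\lam)+M_-(\lam)$ is invertible almost everywhere. The multiplicity of the
absolutely continuous spectrum is $\rank\Gamma_\pm(\lam)$ for the half-line
problems, with any self-adjoint conditions at $0$, and it is
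$\rank\Gamma_+(\lam)+\rank\Gamma_-(\lam)$ for $L_\om$.

\begin{Lemma}\label{lem:weyl}
Let $\im z>0$, $\om^{(j)}\to\om$ and $b_j\to\infty$. Let $N_j$ be an
$n$-dimensional space of data at $0$ such that the corresponding solutions for
$\om^{(j)}$ have non-negative flux at $b_j$. Then $N_j\to E_+(\om,z)$. The same
holds for $E_-$, with non-positive flux at $-b_j$. In particular
$M_\pm(\cdot,z)$ are continuous on $\Omega$.
\end{Lemma}
\begin{Proof}
By (\ref{eq:flux}) these solutions have non-negative flux on $[0,b_j]$. If $N$
is a limit point of $(N_j)$, the solutions for $\om$ with data in $N$ thus have
non-negative flux on $[0,\infty)$. By (\ref{eq:flux}) they are square
integrable there, so $N=E_+$.
\end{Proof}

\subsection{Stationary coefficients}

Let $\Pb$ be a Borel probability measure on $\Omega$ which is invariant and
ergodic under the shifts. The {\bf past} of $\om$ is its restriction to
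$(-\infty,0)$. Given $\om$ with law $\Pb$, draw {\bf copies}
$\om_1,\om_2,\ldots$ independently from the conditional law of $\om$ given its
past. Each copy has law $\Pb$ and has the same past as $\om$. For a function
$f$ on $\Omega$ we write
\[ \delta_jf=f(\om_j)-f(\om). \]

\begin{Definition}
$\Pb$ is {\bf deterministic} if $\om$ is almost surely a measurable function of
its past; equivalently, if $\om_1=\om$ almost surely.
\end{Definition}

Fix $z\in\C$. A matrix function $f$ is {\bf equivariant} if
$f(\theta_t\om)=\Phi(t)f(\om)\Phi(t)^{-1}$. A measurable family $V(\om)$ of
subspaces of $\C^{2n}$, or of $\g$, is {\bf invariant} if for each $t>0$ the
space $V(\theta_t\om)$ is almost surely the image of $V(\om)$ under $\Phi(t)$,
or under conjugation by $\Phi(t)$.

By Oseledets' theorem \cite{Arnold}, $\C^{2n}$ is almost surely a direct sum of
spaces on each of which $t^{-1}\log|\Phi(t)\xi|$ tends to one limit as
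$t\to\pm\infty$. These limits, the Lyapunov exponents, are non-random. With
multiplicity they are $\pm\gamma_j(z)$, where
$\gamma_1\geq\cdots\geq\gamma_n\geq0$. Let $\Xi(\om,z)\in\g$ act on each of the
spaces as multiplication by its exponent. Applying the same theorem to the
restriction to an invariant family gives the following fact.
\begin{description}
\item[(O)] Every invariant family in $\C^{2n}$ is almost surely preserved by
$\Xi$, and every invariant family in $\g$ by $\ad\Xi=[\Xi,\cdot\,]$.
\end{description}

\begin{Lemma}\label{lem:span}
Let $f:\Omega\to\g$ be measurable and equivariant.
\begin{description}
\item[(1)] The span of $\delta_1f,\delta_2f,\ldots$ is almost surely equal to a
space $\cV[f](\om)$ which depends only on the past. The family $\cV[f]$ is
invariant.
\item[(2)] If $h$ is measurable and $\ad h(\om)$ almost surely preserves
$\cV[f](\om)$, then so do $\ad h(\om_j)$ and $\ad\delta_jh$.
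\end{description}
\end{Lemma}
\begin{Proof}
Let $A_t$ be the smallest affine space carrying the conditional law of $f$ given
the coefficients on $(-\infty,t)$, and let $V_t$ be its direction. An
independent sequence with the conditional law for $t=0$ almost surely generates
$A_0$, so $\cV[f]=V_0$. For $t>0$ we have $V_t\subset V_0$, because $f\in A_0$
almost surely. Since $\Phi(t)$ depends only on the coefficients on $(0,t)$,
stationarity gives
\[ V_t(\om)=\Phi(t)^{-1}V_0(\theta_t\om)\Phi(t). \]
Thus $\dim V_t$ and $\dim V_0$ have the same expectation, and $V_t=V_0$ almost
surely. This proves (1). Part (2) holds because $\om_j$ has law $\Pb$ and
$\cV[f](\om_j)=\cV[f](\om)$.
\end{Proof}

\section{Titchmarsh-Weyl matrices on the real axis}\label{sec:real}

We need versions of the reflectionless property \cite{Kotani,Remling} and of the
multiplicity theorem of \cite{KS} which apply to (\ref{eq:ode}). The definitions
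of $E_\pm$, $G$, $P$ and $\cG$ make sense for any symmetric matrices $M_\pm$
with $\Gamma_\pm\geq0$ and $M_++M_-$ invertible. For such a pair let $\tau$ be
the sum of the singular values of
\[ \cT=2\Gamma_+^{1/2}G\Gamma_-^{1/2}, \]
which is the usual transmission matrix of scattering theory.

\begin{Lemma}\label{lem:tau}
\ \begin{description}
\item[(1)] $\tau\leq\rank\Gamma_\pm$. If $\tau=\rank\Gamma_-$, then
$\Gamma_-G\Gamma_-=\frac i2\Gamma_-$.
\item[(2)] $\im\cG\geq0$, and $\tau=\inf_S\tr(S\,\im\cG\,S^T)$, where $S$ runs
over the real symplectic matrices.
\end{description}
\end{Lemma}
\begin{Proof}
(1) Put $\rho=I+2i\Gamma_-^{1/2}G\Gamma_-^{1/2}$. From
$\im G=G^*(\Gamma_++\Gamma_-)G$ we get $\rho^*\rho+\cT^*\cT=I$, so the singular
values of $\cT$ are at most $1$. If $\tau=\rank\Gamma_-$, then $\cT^*\cT$ is the
orthogonal projection onto the range of $\Gamma_-$. Hence
$\rho\Gamma_-^{1/2}=0$, which gives the identity.

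(2) If $\xi=\xi_++\xi_-$ with $\xi_\pm\in E_\pm$, then the imaginary part of
$(J\xi)^*\cG J\xi$ is the flux of $\xi_+$ minus that of $\xi_-$. This is
non-negative. For a real matrix $B\geq0$, the infimum of $\tr(SBS^T)$ is the sum
of the moduli of the eigenvalues of $BJ$. For $B>0$ this follows from
Williamson's normal form \cite{BJ}, and in general by letting $\eps\searrow0$ in
$B+\eps I$. In our case $BJ=(P-\ov P)/2i$. The matrix $(P-\ov P)^2$ commutes
with $P$. On $E_+$ it equals $P(I-\ov P)$, which in the coordinate $u$ is
$4G\Gamma_-G^*\Gamma_+$. On $E_-$ it is likewise $4G\Gamma_+G^*\Gamma_-$. The
eigenvalues of both matrices are the squares of the singular values of $\cT$.
\end{Proof}

\begin{Lemma}\label{lem:limit}
If $x_j\to\pm\infty$ and $\theta_{x_j}\om\to\tilde\om$, then
$\tau(\tilde\om,\lam)\geq\rank\Gamma_\pm(\om,\lam)$ for almost every $\lam$.
\end{Lemma}
\begin{Proof}
By symmetry we may take the upper sign. Let $C$ be a constant symmetric matrix
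with $\im C>0$, and let $\tau^C(\lam)$ be the value of $\tau$ for the pair
$M_+(\om,\lam)$, $C$. By (\ref{eq:flux}), for $x\geq0$ and $\im z>0$ the matrix
$\Phi(x)$ takes the graph of $-C$ to the graph of $-C(x,z)$, where $C(x,\cdot)$
is a symmetric Herglotz function. Let $\cG_x(z)$ be formed from the pair
$M_+(\theta_x\om,z)$, $C(x,z)$. Then $\cG_x=\Phi(x)\cG_0\Phi(x)^T$, and
$\Phi(x)$ is real symplectic on the real axis.

By Lemma \ref{lem:tau}(2), each function $\tr(S\,\im\cG_x(z)\,S^T)$ is
non-negative and harmonic, with boundary values at least $\tau^C$. It therefore
dominates the Poisson integral of $\tau^C$. Take the infimum over $S$, put
$x=x_j$ and use Lemma \ref{lem:weyl}. We find that $\tau(\tilde\om,z)$ dominates
the same Poisson integral, so $\tau(\tilde\om,\lam)\geq\tau^C(\lam)$ almost
everywhere.

By continuity in $C$, one null set serves for all $C$. For fixed $\lam$ take
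$C=-\ov{M_+(\om,\lam)}+i\eps I$. The singular values of $\cT$ are then
$2\sqrt{\mu(\mu+\eps)}/(2\mu+\eps)$, with $\mu$ running over the eigenvalues of
$\Gamma_+$. Their sum tends to $\rank\Gamma_+$ as $\eps\searrow0$.
\end{Proof}

\begin{Proposition}\label{prop:real}
For almost every real $\lam$ the following hold almost surely.
\begin{description}
\item[(1)] $\Gamma_+$ and $\Gamma_-$ have the same rank $r$, and
$\Gamma_-G\Gamma_-=\frac i2\Gamma_-$.
\item[(2)] Exactly $2r$ of the $2n$ Lyapunov exponents vanish.
\item[(3)] $\Xi$ preserves $E_-$, and on $E_-$ the matrix $\ov Q$ agrees with a
polynomial in $\Xi$.
\end{description}
\end{Proposition}
\begin{Proof}
By Poincar\'e's recurrence theorem, Lemma \ref{lem:limit} applies almost surely
with $\tilde\om=\om$ and with both signs. Lemma \ref{lem:tau}(1) and Fubini's
theorem give (1).

Suppose that $2j>0$ exponents vanish at $\lam$. We show that $r\geq j$,
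following \cite{KS}. The sums $\Lambda_l=\gamma_1+\cdots+\gamma_l$ are
subharmonic in $\C$ \cite{CS}. For almost every real $\lam$, the Riesz measure
of $\Lambda_n$ gives mass $O(\eps)$ to the disc $|z-\lam|\leq\eps$. By Jensen's
formula, the mean of $\Lambda_n$ over the boundary of this disc is
$\Lambda_n(\lam)+O(\eps)$. The mean of $\Lambda_{n-j}$ is at least
$\Lambda_{n-j}(\lam)=\Lambda_n(\lam)$. As $\Lambda_n\geq\Lambda_{n-j}$, there
are points $z\to\lam$, approaching non-tangentially from above, at which
\begin{equation}\label{eq:small}
\Lambda_n(z)-\Lambda_{n-j}(z)=O(\im z).
\end{equation}
Give $E_+(\om,z)$ the norm $(u^*\Gamma_+u)^{1/2}$, which for fixed $z$ is
uniformly equivalent to the Euclidean norm. By (\ref{eq:flux}), $\Phi(1)$
decreases its square by $\im z\int_0^1|y|^2\geq c\,\im z\,|u|^2$. By compactness,
$c>0$ can be chosen independent of $\om$ and of $z$ near $\lam$. Hence the $j$th
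largest singular value of this contraction satisfies
$s_j^2\leq1-c\,\im z/\mu_j$, where $\mu_j$ is the $j$th largest eigenvalue of
$\Gamma_+$. The exponents on $E_+$ are $-\gamma_n,\ldots,-\gamma_1$, so
\[ \Lambda_n(z)-\Lambda_{n-j}(z)\geq-\Ex\log(s_1\cdots s_j)
   \geq\tfrac c2\,\im z\;\Ex(1/\mu_j). \]
By (\ref{eq:small}) and Fatou's lemma, $\mu_j(\lam)>0$ almost surely. Thus
$\dim\ker\Xi\leq2r$.

Now consider the invariant families $Z_0=E_-\cap\ov{E_+}$ and
$Z_1=E_-\cap\ov{E_-}$. They meet only in $0$, and $Z_1=Y\ker\Gamma_-$ has
dimension $n-r$. By (1),
\[ (\ov{M_+}+M_-)\ov G\Gamma_-=-\Gamma_-+2i\Gamma_-\ov G\Gamma_-=0, \]
so $Z_0$ contains the range of $Y\ov G\Gamma_-$. Therefore
$E_-=Z_0\oplus Z_1$, and the flux $-u^*\Gamma_-u$ is negative definite on $Z_0$.

The flux is independent of $x$, so it vanishes on any eigenvector of $\Xi$ with
non-zero eigenvalue. By (O) it follows that $Z_0\subset\ker\Xi$. Also
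$\ov{Z_0}\subset E_+\cap\ker\Xi$. Hence $\ker\Xi=Z_0\oplus\ov{Z_0}$, which
proves (2). It also shows that $\Xi$, which preserves $Z_1$ by (O), is
invertible on $Z_1$. Since $\ov Q=I$ on $Z_0$ and $\ov Q=-I$ on $Z_1$, we obtain
(3).
\end{Proof}

\section{Solutions for large $z$}\label{sec:large}

Write $z=k^{2n}$, and let $\cE=\{\eps:\eps^{2n}=(-1)^n\}$. This is a regular
$2n$-gon containing $\pm i$. Introduce coordinates $g=(g_\eps)_{\eps\in\cE}$ by
$y^{[j]}=\sum_\eps(k\eps)^jg_\eps$, $0\leq j<2n$. Then (\ref{eq:ode}) becomes
\begin{equation}\label{eq:g}
g'=\big(k\,{\rm diag}(\eps)+B(x,k)\big)g,
\end{equation}
where $B$ is a polynomial in $1/k$ and $B=O(1/|k|)$ uniformly in $x$ and $\om$.
From now on $|k|>r_0$, where $r_0$ is large and depends only on $n$ and $K$.

Call a real number $\beta$ a {\bf cut} if its distance from every $\re k\eps$ is
at least $\frac12$. A {\bf cluster} is a non-empty set
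$\kappa=\{\eps:\beta<\re k\eps<\beta'\}$, where $\beta$ and $\beta'$ are cuts.
Let $F_\kappa(\om,k)$ consist of the data $\xi$ for which $\Phi(x)\xi$ is
$O(e^{\beta x})$ as $x\to-\infty$ and $O(e^{\beta'x})$ as $x\to+\infty$.

\begin{Lemma}\label{lem:asym}
\ \begin{description}
\item[(1)] A partition of $\cE$ into clusters gives a splitting
$\C^{2n}=\bigoplus F_\kappa$. Its projections $P_\kappa(\om,k)$ are measurable
in $\om$, equivariant, holomorphic in $k$, and real when $z$ is real. In the
coordinates $g$ they differ from the coordinate projections by $O(1/|k|)$.
\item[(2)] The sum of the $F_\kappa$ to the right of a cut depends only on the
past.
\item[(3)] If $\{\eps\}$ is a cluster, the solution with data in $F_\eps$ and
$g_\eps(0)=1$ satisfies
\[ g(x)=\exp\big(k\eps x+O(|x|/|k|)\big)\big(e_\eps+O(1/|k|)\big), \]
where $e_\eps$ is the coordinate vector. The estimates are uniform in $x$ and
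$\om$.
\end{description}
\end{Lemma}
\begin{Proof}
For a cut $\beta$, the system with matrix $k\,{\rm diag}(\eps)-\beta I$ has a
Green's function on $\R$ bounded by $e^{-|x-x'|/2}$. For the system perturbed by
$B$, the Neumann series converges to a Green's function which differs from this
one by $O(|k|^{-1}e^{-|x-x'|/4})$. This is the roughness theorem for exponential
dichotomies \cite{Coppel}. Its limit at $x=0-$, $x'=0$ gives the projection onto
the data of solutions which are $O(e^{\beta x})$ at $-\infty$, along the data of
those which are $O(e^{\beta x})$ at $+\infty$. These projections are nested, and
the $P_\kappa$ are their differences. This gives (1) and (2). In (3), part (1)
applied to $\theta_x\om$ gives $g(x)=g_\eps(x)(e_\eps+O(1/|k|))$. Then
(\ref{eq:g}) gives $g_\eps'/g_\eps=k\eps+O(1/|k|)$.
\end{Proof}

Two of the numbers $\re k\eps$ can coincide only when the corresponding $k\eps$
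are complex conjugates, and then $z$ is real. Their order is therefore constant
in the sector $0<\arg k<\pi/2n$, which corresponds to $\im z>0$. Let $D$ be the
part of this sector where $|k|>r_0$ and the numbers $\re k\eps$ are more than
$1$ apart. It is open and connected, and it contains the distant part of every
ray in the sector.

For $k\in D$ every $\{\eps\}$ is a cluster. The form $\xi^TJ\xi'$ is constant on
pairs of solutions, so by Lemma \ref{lem:asym}(3) it vanishes on
$F_\eps\times F_{\eps'}$ unless $\eps'=-\eps$. Hence the matrices
\[ H_\eta(\om,k)=\sum_\eps\eta(\eps)P_\eps(\om,k),\qquad
   \eta:\cE\to\C\ \text{ odd}, \]
form a Cartan subalgebra of $\g$. Note that $Q=H_\eta$ for
$\eta(\eps)=-{\rm sgn}\re k\eps$.

We label the {\bf roots} by the complex numbers $\alpha=\eps-\eps'\neq0$. Such a
number determines the pair $(\eps,\eps')$ up to replacement by $(-\eps',-\eps)$.
The root space $\g_\alpha(\om,k)$ is the line in $\g$ whose elements map
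$F_{\eps'}$ to $F_\eps$ and $F_{-\eps}$ to $F_{-\eps'}$, and vanish on the other
summands. On this line $\ad H_\eta$ is multiplication by
$\alpha(\eta):=\eta(\eps)-\eta(\eps')$. We call $\alpha$ {\bf positive} if
$\re k\alpha>0$ on $D$.

\section{The coupling number}\label{sec:coupling}

By Lemma \ref{lem:asym}(2), $H_\eta(\om,k)$ and $H_\eta(\om_j,k)$ preserve the
same complete flag and act by the same scalars on its quotients. So
$\delta_jH_\eta$ lies in the sum of the positive root spaces $\g_\alpha(\om,k)$.

\begin{Definition}
Let $R$ be the set of positive roots $\alpha$ such that, for some $\eta$ and with
positive probability, the $\g_\alpha$ component of $\delta_1H_\eta$ does not
vanish identically on $D$. Write $\eps\sim\eps'$ if $\eps=\eps'$ or if one of
$\pm(\eps-\eps')$ lies in $R$.
\end{Definition}

Call $k\in D$ {\bf generic} if the numbers $\re k\alpha$, for positive $\alpha$,
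are more than $1$ apart, and if for each $\alpha\in R$ the $\g_\alpha$ component
of some $\delta_1H_\eta$ is non-zero at $k$ with positive probability. The
components are holomorphic, so the second condition removes only a discrete
subset of $D$. Thus every subsector contains generic points.

\begin{Lemma}\label{lem:lie}
Let $k$ be generic. Then almost surely $\cV[H_\eta]$ is a sum of root spaces
$\g_\alpha$ with $\alpha\in R$, including all those for which
$\alpha(\eta)\neq0$. Moreover
$\mathfrak n=\bigoplus_{\alpha\in R}\g_\alpha$ is a Lie algebra.
\end{Lemma}
\begin{Proof}
The Lyapunov exponent of the invariant family $\g_\alpha$ is
$\re k\alpha+O(1/|k|)$, and these numbers are distinct. By Lemma
\ref{lem:span}(1) and (O), $\cV[H_\eta]$ is a sum of positive root spaces. The
set of roots which occur is shift invariant, and so it is non-random. Since $k$
is generic, $\sum_\eta\cV[H_\eta]=\mathfrak n$.

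Being a sum of root spaces, $\cV[H_\eta]$ is preserved by every
$\ad H_\zeta(\om)$. By Lemma \ref{lem:span}(2) it is preserved by
$\ad H_\zeta(\om_j)$ and by $\ad\mathfrak n$. Hence $\mathfrak n$ is a Lie
algebra. Finally,
\[ [\delta_jH_\zeta,H_\eta(\om)]=-[H_\zeta(\om_j),\delta_jH_\eta]\in\cV[H_\eta]. \]
Thus $[\mathfrak n,H_\eta(\om)]\subset\cV[H_\eta]$, which is the remaining
assertion.
\end{Proof}

The sector $0<\arg k<\pi/2n$ is bounded by the rays through $k_0=1$ and
$k_1=e^{i\pi/2n}$, on which $z$ is real. For $\nu=0,1$ define a reflection
$\sigma_\nu$ of the plane by $k_\nu\sigma_\nu(w)=\ov{k_\nu w}$. Both reflections
preserve $\cE$, and their product is a rotation through $\pi/n$. They therefore
generate the whole symmetry group of the polygon. The next lemma is the central
step of the paper.

\begin{Lemma}\label{lem:reflect}
The relation $\sim$ is invariant under $\sigma_0$ and $\sigma_1$.
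\end{Lemma}
\begin{Proof}
Fix $\nu$ and let
\[ \Sigma_\nu=\{k:|k|>r_0,\ |\arg(k/k_\nu)|<\pi/4n\}. \]
The orbits of $\sigma_\nu$ in $\cE$, which have one or two points, are clusters
throughout $\Sigma_\nu$. A pair $\{\eps,\eps'\}$ forming an orbit is fixed by
$\sigma_\nu$. So take distinct orbits $\kappa$ and $\kappa'$, with $k_\nu\kappa$
to the right of $k_\nu\kappa'$. We must show that
$R'=R\cap(\kappa-\kappa')$ is invariant under $\sigma_\nu$. We may suppose that
$l=|R'|>0$. Put $s=\sum_{\alpha\in R'}\alpha$.

\smallskip\noindent{\em Step 1: a line which continues across the ray.}
Let $\eta(\eps)=\re k_\nu\eps$. This function is constant on orbits, so $H_\eta$
is defined on all of $\Sigma_\nu$. The matrices
\begin{equation}\label{eq:fj}
f_j(k)=P_\kappa(\om,k)\,\delta_jH_\eta(k)\,P_{\kappa'}(\om,k)
\end{equation}
are holomorphic on $\Sigma_\nu$ and real on its central ray. For
$k\in D\cap\Sigma_\nu$ they lie in the $l$-dimensional space
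\[ \cW(\om,k)=\bigoplus_{\alpha\in R'}P_\kappa\,\g_\alpha P_{\kappa'} . \]
By Lemma \ref{lem:lie} they almost surely span it at a fixed generic point. So
some exterior product $w(k)$ of $l$ of them is not identically zero.

Realise the copies as measurable functions of $\om$ and of an independent
auxiliary variable, and fix a typical value of that variable. Taking the first
non-zero product, we obtain a measurable choice $w(\om,\cdot)$, for almost every
$\om$. It is holomorphic on $\Sigma_\nu$ and real on the ray, and
$w(\om,k)\in\bigwedge^l\cW(\om,k)$ on $D\cap\Sigma_\nu$.

Let $\rho_t(k)$ be the $l$th exterior power of conjugation by $\Phi(t)$. This
conjugation takes $\cW(\om,k)$ to $\cW(\theta_t\om,k)$. Hence, almost surely and
for all positive integers $t$,
\begin{equation}\label{eq:ct}
\rho_t(k)\,w(\om,k)=c_t(k)\,w(\theta_t\om,k)
\end{equation}
with $c_t$ meromorphic. This holds first on $D\cap\Sigma_\nu$, and then on
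$\Sigma_\nu$ by analytic continuation. The function $c_t$ is real on the ray, so
$|c_t|$ is symmetric about it.

\smallskip\noindent{\em Step 2: its growth rate is harmonic.}
Holomorphic maps on $\Sigma_\nu$ form a separable metric space. By Poincar\'e's
theorem we can fix $\om$, and integers $t_j\to\infty$, such that
$w(\theta_{t_j}\om,\cdot)\to w(\om,\cdot)$ locally uniformly. Near any compact
set avoiding the zeros of $w(\om,\cdot)$, the functions
$t_j^{-1}\log|c_{t_j}|$ are harmonic for large $j$. By (\ref{eq:g}) and
(\ref{eq:ct}) they are bounded in modulus by $C|k|+o(1)$, with $C$ independent
of the set. A subsequence therefore converges to a harmonic function $h$ with
$|h(k)|\leq C|k|$. The zeros of $w$ are isolated, so $h$ extends harmonically to
$\Sigma_\nu$. It is symmetric about the ray.

For $k\in D\cap\Sigma_\nu$, Lemma \ref{lem:asym} shows that conjugation by
$\Phi(t)$ stretches $P_\kappa\g_\alpha P_{\kappa'}$ at the exponential rate
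$\re k\alpha+O(1/|k|)$. These lines are independent, uniformly in $\om$. Hence
\[ h(k)=\re ks+O(1/|k|),\qquad k\in D\cap\Sigma_\nu . \]
As $N\to\infty$, a subsequence of $h(Nk)/N$ converges to a function which is
harmonic in $|\arg(k/k_\nu)|<\pi/4n$ and symmetric about the ray. This function
equals $\re ks$ in one half of the sector, and so in all of it. Its symmetry
means that $k_\nu s$ is real.

\smallskip\noindent{\em Step 3: conclusion.}
The points of $k_\nu(\kappa-\kappa')$ have a common real part, and their
imaginary parts form a set $\{\pm a\pm b\}$. By Step 2, the imaginary parts of
the points of $k_\nu R'$ have sum zero. A subset of $\{\pm a\pm b\}$ with sum
zero is symmetric about $0$. Indeed its complement also has sum zero, and one of
the two has at most two elements. Thus $\sigma_\nu R'=R'$.
\end{Proof}

\begin{Theorem}\label{thm:m}
There is a divisor $m$ of $2n$ such that $\eps\sim\eps'$ if and only if
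$\eps^m=(\eps')^m$.
\end{Theorem}
\begin{Proof}
By Lemma \ref{lem:reflect}, $\sim$ is invariant under every symmetry of $\cE$.
Let $\eps_1\sim\eps_2\sim\eps_3$ be distinct. They are not collinear, so there
is a $k$, with $k^{2n}$ non-real, such that
$\re k\eps_1>\re k\eps_2>\re k\eps_3$. The symmetry group permutes transitively
the $4n$ sectors on which $k^{2n}$ is non-real. After applying a symmetry to the
three points we may therefore assume that $0<\arg k<\pi/2n$. Then
$\eps_1-\eps_2$ and $\eps_2-\eps_3$ lie in $R$. Since
\[ [\g_{\eps_1-\eps_2},\g_{\eps_2-\eps_3}]=\g_{\eps_1-\eps_3}, \]
Lemma \ref{lem:lie} gives $\eps_1\sim\eps_3$. So $\sim$ is an equivalence
relation invariant under the rotations of $\cE$. Its classes are then the orbits
of a subgroup of the rotations, whose order we call $m$.
\end{Proof}

We call $m$ the {\bf coupling number} of $\Pb$.

\section{The case $m=1$}

If $\Pb$ is deterministic then $R$ is empty and $m=1$. For the converse we use
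an argument from inverse spectral theory which goes back to Leibenzon; see
\cite{Yurko}.

\begin{Theorem}\label{thm:one}
If $m=1$, then $\Pb$ is deterministic.
\end{Theorem}
\begin{Proof}
Since $R$ is empty, almost surely $F_\eps(\om_1,k)=F_\eps(\om,k)$ for all $\eps$
and all $k\in D$. Fix $x$. The matrix $\Phi(x,\om,z)\Phi(x,\om_1,z)^{-1}$ is an
entire function of order at most $1/(2n)$. By Lemma \ref{lem:asym}(3), in the
coordinates $g$ it is $I+O(1/|k|)$ as $z\to i\infty$. In the original
coordinates its first row therefore tends to $(1,0,\ldots,0)$. By conjugation
the same is true as $z\to-i\infty$. By the Phragm\'en-Lindel\"of and Liouville
theorems this row is constant. Thus the equations (\ref{eq:ode}) for $\om$ and
$\om_1$ have the same solutions $y$, for every $z$.

Let $a_j$ be the difference of the two coefficients $p_j$. On a bounded interval
we have
\[ \sum_{j<n}\int a_j\,y^{(j)}\,\ov{\phi^{(j)}}\,dx=0 \]
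for every test function $\phi$ and every such $y$. These $y$ include the
eigenfunctions of the regular problem with form domain $H^n$, whose span is
dense in $H^n$. So we may take $y=\phi=e^{isx}\chi(x)$, with $\chi$ a test
function and $s$ real. If $j$ is the largest index with $a_j\neq0$, the
coefficient of $s^{2j}$ gives $\int a_j|\chi|^2=0$ for every $\chi$, which is a
contradiction. Hence $\om_1=\om$.
\end{Proof}

\section{The case $m>1$}

For a symmetric $n\times n$ matrix $S$ put $X_S=YSY^TJ\in\g$. Since $Y$ depends
only on the past, (\ref{eq:P}) gives
\begin{equation}\label{eq:dQ}
\delta_jQ=2X_{\delta_jG}.
\end{equation}
Let $\cU$ be the span of the matrices $\delta_jG$, so that
$\cV[Q]=\{X_S:S\in\cU\}$. For $a,b\in\C^n$ write $a\cdot b=ab^T+ba^T$; this
vanishes only if $a=0$ or $b=0$. For a class $c$ of $\sim$, let $n_c$ be the
number of $\eps\in c$ with $\re k\eps>0$ on $D$. If $m$ is even, then $-c=c$ and
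$n_c=m/2$. If $m$ is odd, then $-c\neq c$ and $n_c=(m\pm1)/2$. In both cases
$n_c\geq1$.

The next lemma transfers our information from large $z$ to the whole real axis.

\begin{Lemma}\label{lem:model}
For almost every real $\lam$ there is almost surely a splitting
$\C^n=\bigoplus_cU_c$, with $\dim U_c=n_c$, such that
\begin{equation}\label{eq:model}
\cU={\rm Span}\{a\cdot b:\ a\in U_c,\ b\in U_{-c},\ c\text{ a class}\}.
\end{equation}
For each $c$, the matrix $\Gamma_-(\lam)$ vanishes on $U_c$ or on $U_{-c}$.
\end{Lemma}
\begin{Proof}
First let $k\in D$. For $\re k\eps>0$ write $F_\eps=\C\,Yu_\eps$. The $u_\eps$
form a basis of $\C^n$. The matrix $X_{u_\eps\cdot u_{\eps'}}$ spans
$\g_{\eps+\eps'}$, and $\eps+\eps'\in R$ precisely when $\eps\sim-\eps'$. By
(\ref{eq:dQ}), all the $\delta_jG$ lie in the right hand side of
(\ref{eq:model}), with $U_c$ spanned by the $u_\eps$ for $\eps\in c$. By Lemma
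\ref{lem:lie} they almost surely span it at a fixed generic point $k_*$. Choose
a basis from among them, and let $w(z)$ be its exterior product. The coordinates
of $w$ are polynomials in entries of Herglotz matrices.

The spaces of the form (\ref{eq:model}) make up one orbit $\mathcal O$ of
$GL_n(\C)$ in a Grassmannian. Such an orbit is Zariski open in its closure
\cite{Borel}. For $z$ near $z_*=k_*^{2n}$, the vector $w(z)$ satisfies the
homogeneous equations of $\ov{\mathcal O}$, and $w\wedge\delta_jG=0$ for every
$j$. These identities persist for $\im z>0$ and almost everywhere on $\R$. Some
homogeneous polynomial of positive degree vanishes on
$\ov{\mathcal O}\setminus\mathcal O$ but not at $w(z_*)$. Its value at $w(z)$ is
of bounded type, and so is non-zero almost everywhere on $\R$. With Fubini's
theorem this proves (\ref{eq:model}).

Now $\Gamma_-$ depends only on the past. Proposition \ref{prop:real}(1), applied
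to $\om$ and to $\om_j$, gives $\Gamma_-(\delta_jG)\Gamma_-=0$. Hence
$(\Gamma_-a)\cdot(\Gamma_-b)=0$ for all $a\in U_c$ and $b\in U_{-c}$, which
proves the last assertion.
\end{Proof}

\subsection{Even $m$}

\begin{Theorem}\label{thm:even}
If $m$ is even then, for almost every real $\lam$, $\gamma_n(\lam)>0$ and almost
surely $\Gamma_\pm(\lam)=0$.
\end{Theorem}
\begin{Proof}
Here $-c=c$, so Lemma \ref{lem:model} gives $\Gamma_-=0$. Now use Proposition
\ref{prop:real}.
\end{Proof}

\subsection{Odd $m$}

\begin{Theorem}\label{thm:mult}
If $m\geq3$ is odd then, for almost every real $\lam$, almost surely
$\rank\Gamma_\pm(\lam)\leq n/m$.
\end{Theorem}
\begin{Proof}
Suppose that $H\in\g$ preserves $E_-$, say $HY=Yh$. Then
$[H,X_S]=X_{hS+Sh^T}$. So $\ad H$ preserves $\cV[Q]$ if and only if
\[ (ha)\cdot b+a\cdot(hb)\in\cU\qquad(a\in U_c,\ b\in U_{-c}). \]
For $c'\neq c$, the component of this matrix in the span of
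$U_{c'}\cdot U_{-c}$ comes from the first term alone, because $c\neq-c$. The
condition therefore says exactly that $h$ preserves every $U_c$.

By Lemma \ref{lem:span}(1) and (O), $\ad\Xi$ preserves $\cV[Q]$. By Proposition
\ref{prop:real}(3) and the criterion just found, so does $\ad\ov Q$. By Lemma
\ref{lem:span}(2), so does every $\ad\ov{\delta_jQ}$. Hence
\begin{equation}\label{eq:bracket}
[\ov{X_S},X_S]\in\cV[Q]\qquad\text{for all }S\in\cU.
\end{equation}

Label a pair of opposite classes so that $\Gamma_-U_c=0$, and suppose that
$\Gamma_-b\neq0$ for some $b\in U_{-c}$. Let $0\neq a\in U_c$ and
$S=a\cdot b$. As $\Gamma_-$ is real we have $\Gamma_-\ov a=0$, so
$\ov Y\ov a=Y\ov a$. Using also $Y^TJ\ov Y=-2i\Gamma_-$, we find
\[ [\ov{X_S},X_S]=2i\,(b^*\Gamma_-b)\,X_{a\cdot\ov a}. \]
By (\ref{eq:bracket}), $a\cdot\ov a\in\cU$. By (\ref{eq:model}) this forces
$\ov a\in U_{-c}$. Thus $\ov{U_c}\subset U_{-c}\cap\ker\Gamma_-$, and the rank of
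$\Gamma_-$ on $U_{-c}$ is at most $n_{-c}-n_c\leq1$. There are $n/m$ pairs of
classes, and each contributes at most $1$ to $\rank\Gamma_-$.
\end{Proof}

\begin{Theorem}\label{thm:high}
If $m\geq3$ is odd, then almost surely the spectrum of $L_\om$ in
$(\lam_0,\infty)$ is purely absolutely continuous, where $\lam_0=r_0^{2n}$.
\end{Theorem}
\begin{Proof}
Use the matrices (\ref{eq:fj}) with $\nu=0$, $\kappa=\{i,-i\}$ and
$\kappa'=\{\eps,\ov\eps\}$, where $\eps=ie^{2\pi i/m}$. We have $\eps\sim i$ and
$\ov\eps\sim-i$, but $i\not\sim-i$. So $\cW$ consists of the maps
$F_{\kappa'}\to F_\kappa$ which send $F_\eps$ to $F_i$ and $F_{\ov\eps}$ to
$F_{-i}$. Choose constant linear combinations $f$, $\tilde f$ of the $f_j$ which
are independent at a generic point, with $\tilde f:F_{\kappa'}\to F_\kappa$
invertible there. Let $A$ be the trace-free part of $f\tilde f^{-1}$ on
$F_\kappa$, extended by zero on the other clusters. It is meromorphic on all of
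$\Sigma_0$ and is not identically zero.

On $D\cap\Sigma_0$ we have
\[ A=a\,QP_\kappa,\qquad QP_\kappa=P_i-P_{-i},\qquad a^2=\tfrac12\tr A^2, \]
where $a=\frac12\tr(AQP_\kappa)$. The first and last identities extend to the
upper half of $\Sigma_0$. Since $\tr A^2$ is meromorphic on $\Sigma_0$, the
functions $a$ and $QP_\kappa=A/a$ continue analytically from above to every
point of $(r_0,\infty)$ outside a locally finite set. The matrix $Q-QP_\kappa$
is a signed sum of cluster projections, and so is holomorphic on $\Sigma_0$.

Hence $\cG$ continues analytically to $(\lam_0,\infty)$ outside a locally finite
set. On each compact subinterval, the singular subspace of $L_\om$ is therefore
spanned by finitely many eigenfunctions. For an ergodic family, the span of the
eigenfunctions belonging to an interval almost surely has dimension $0$ or
$\infty$ \cite{PF}. So this subspace is trivial.
\end{Proof}

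\section{The sharp form of Kotani's theorem}

We first show that the odd case occurs. The construction uses the classical fact
that unequal deficiency indices force absolutely continuous spectrum.

\begin{Proposition}\label{prop:example}
Let $q\geq3$ be an odd divisor of $n$. For some $K$ there is an ergodic
non-deterministic $\Pb$, with smooth coefficients and a finite range of
dependence, for which the absolutely continuous spectrum of $L_\om$ has
multiplicity at least $2$ on $(0,\infty)$ and at least $2n/q$ on an interval
about $0$.
\end{Proposition}
\begin{Proof}
Attach an interval of length $1$ to each point of a Poisson process, and let
$\varphi$ be the convolution of the indicator of their union with a fixed smooth
bump function. Let $\Pi$ be a real monic polynomial of degree $n/q$ whose zeros
are simple and positive. With $\partial=d/dx$, put
\[ A=i(\partial^q+\varphi\partial+\partial\varphi),\qquad \ell=\Pi(A^2). \]
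Then $\ell$ is real and formally symmetric, with leading term
$(-1)^n\partial^{2n}$. So it has the form (\ref{eq:ode}), and the $p_j$ are
polynomials in $\varphi$ and its derivatives. The coefficient $p_{n-(q-1)/2}$ is
a non-zero multiple of $\varphi$. The coefficients thus form a bounded,
non-constant stationary process with a finite range of dependence, and such a
process is ergodic and non-deterministic.

The lower order part of $A$ has relative bound zero. So $A$ is self-adjoint on
$H^q(\R)$, and $L_\om=\Pi(A^2)$. Also its minimal operators $A_\pm$ on the two
half-lines have the same deficiency indices as those of $i\partial^q$. These are
$(q+1)/2$ and $(q-1)/2$, in opposite orders for $A_+$ and $A_-$.

Thus $A_+$ has a maximal symmetric extension $A_+'$ which is not self-adjoint,
and $A_-\oplus A_+'$ has a self-adjoint extension $\tilde A$. The Cayley
transform of $\tilde A$, or its inverse, restricts to a non-unitary isometry of
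$L^2(0,\infty)$. It therefore has a wandering vector, whose spectral measure is
Lebesgue measure on the circle. The resolvents of $A$ and $\tilde A$ differ by
an operator of finite rank, so their absolutely continuous parts are unitarily
equivalent \cite{Kato}. Hence $A$ has absolutely continuous multiplicity at
least $1$ on all of $\R$. The multiplicity for $L_\om$ at almost every $\lam$ is
then at least the number of real solutions $\mu$ of $\Pi(\mu^2)=\lam$.
\end{Proof}

The preceding results combine to give the main theorem. Recall the number $d(n)$
from (\ref{eq:dn}).

\begin{Theorem}\label{thm:main}
Let $\Pb$ be ergodic and non-deterministic. Then exactly one of the following
holds.
\begin{description}
\item[(A)] Almost surely $L_\om$ has no absolutely continuous spectrum, and for
almost every real $\lam$ no Lyapunov exponent vanishes.
\item[(B)] The coupling number $m$ is an odd divisor of $n$, and $m\geq3$.
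Almost surely the absolutely continuous spectrum of $L_\om$ has multiplicity at
most $2n/m$, and the spectrum above a point $\lam_0(n,K)$ is non-empty and
purely absolutely continuous.
\end{description}
The largest multiplicity of absolutely continuous spectrum over all such $\Pb$
and all $K$ is exactly $2d(n)$. In particular, non-determinism always excludes
absolutely continuous spectrum in order $2n$ if and only if $n$ is a power of
two.
\end{Theorem}
\begin{Proof}
By Theorems \ref{thm:m} and \ref{thm:one}, $m$ is a divisor of $2n$ greater than
$1$. If it is even, Theorem \ref{thm:even} gives (A). If it is odd, Theorems
\ref{thm:mult} and \ref{thm:high} give (B); the spectrum above $\lam_0$ is
non-empty because $L_\om$ is unbounded above. In case (B) we have
$n/m\leq d(n)$. Proposition \ref{prop:example} shows that the bound is attained.
\end{Proof}

The theorem also says something about a single problem, with no probability
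given in advance.

\begin{Corollary}
Let $\om\in\Omega$, and suppose that the problem on $[0,\infty)$ has absolutely
continuous spectrum of multiplicity greater than $d(n)$ on a set of positive
measure. Then every ergodic measure carried by the set of limit points of
$\theta_x\om$, $x\to+\infty$, is deterministic.
\end{Corollary}
\begin{Proof}
By Lemmas \ref{lem:limit} and \ref{lem:tau}(1), every such limit point has
$\rank\Gamma_\pm>d(n)$ almost everywhere on that set. Now apply Theorem
\ref{thm:main}.
\end{Proof}

\section{Interval truncation on the real axis}

Truncate $[0,\infty)$ to $[0,b]$, and impose $n$ self-adjoint boundary
conditions, real or complex, at $x=b$. The solutions which satisfy them have
$v(0)=W_b(z)u(0)$, where $W_b$ is a meromorphic Herglotz function which is
Hermitian on the real axis. For $n=2$ this is the matrix $W_R$ of \cite{BGM},
evaluated at $x=0$. By Lemma \ref{lem:weyl}, $W_b(z)\to M_+(z)$ as $b\to\infty$
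whenever $\im z>0$. The following elementary lemma describes what happens for
real $z$.

\begin{Lemma}\label{lem:measure}
Let $b_j\to\infty$, with any self-adjoint conditions at $b_j$, and let
$\Delta\subset\R$ have finite measure. Then $W_{b_j}$ converges in measure on
$\Delta$ if and only if $\Gamma_+=0$ almost everywhere on $\Delta$. The limit is
then $M_+$.
\end{Lemma}
\begin{Proof}
The Cayley transforms $\Theta_j=(W_{b_j}-iI)(W_{b_j}+iI)^{-1}$ are analytic
contractions, unitary on $\R$. For $\im z>0$ they converge to the Cayley
transform $\Theta$ of $M_+$, so their boundary values converge weak-$*$. In the
Hilbert-Schmidt norm, therefore,
\[ \int_\Delta\|\Theta_j-\Theta\|^2\,d\lam\longrightarrow
   \int_\Delta\big(n-\|\Theta\|^2\big)\,d\lam . \]
The right hand side vanishes exactly when $\Theta$ is unitary almost everywhere
on $\Delta$, that is, when $\Gamma_+=0$ there. Finally, a limit of $\Theta_j$ in
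measure must agree with the weak-$*$ limit.
\end{Proof}

\begin{Theorem}\label{thm:trunc}
Let $n$ be a power of two, and let $\Pb$ be ergodic and non-deterministic. Then
the following hold almost surely.
\begin{description}
\item[(1)] For all $b_j\to\infty$ and all self-adjoint conditions at $b_j$,
$W_{b_j}\to M_+$ in measure on bounded subsets of $\R$.
\item[(2)] With the Dirichlet conditions $u(b)=0$ at $b=1,2,\ldots$, for almost
every real $\lam$,
\[ \limsup_{b\to\infty}\frac1b\log\|W_b(\lam)-M_+(\lam)\|
   \leq-2\gamma_n(\lam)<0 . \]
\end{description}
If $n$ is not a power of two, then for some $K$ there is an ergodic
non-deterministic $\Pb$ for which, almost surely, no sequence $W_{b_j}$ with
$b_j\to\infty$ converges in measure on any subset of $(0,\infty)$ of positive
measure.
\end{Theorem}
\begin{Proof}
Part (1) follows from Theorem \ref{thm:main} and Lemma \ref{lem:measure}. The
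last statement follows from the same lemma and Propositions \ref{prop:example}
and \ref{prop:real}(1).

We turn to (2). For almost every $(\om,\lam)$ we have $\gamma_n(\lam)>0$, and
the solutions which decay exponentially at $+\infty$ form a space of dimension
$n$. Their data at $0$ form a graph $v=Mu$, unless $\lam$ is one of the
countably many Dirichlet eigenvalues on $[0,\infty)$. Let $(U,V)$ and
$(U_L,V_L)$ be the matrix solutions with initial values $(I,M)$ and $(0,I)$, and
put $W_L=V_LU_L^{-1}$. Then
\[ \|U(b)\|+\|V(b)\|\leq e^{-(\gamma_n-o(1))b}. \]
The Dirichlet condition gives $U(b)+U_L(b)(W_b-M)=0$, and
$U^TV_L-V^TU_L=I$ since $\Phi$ is symplectic. Hence
\[ W_b-M=-\big(U(b)^TW_L(b)-V(b)^T\big)U(b). \]

The functions $-W_L(b,z)$ are Herglotz. At $z=i$ they are bounded uniformly in
$b=1,2,\ldots$, by Lemma \ref{lem:weyl} and the compactness of $\Omega$. By
Kolmogorov's weak type inequality, the set of $\lam$ in a bounded interval for
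which $\|W_L(b,\lam)\|>b^2$ has measure $O(b^{-2})$. By the Borel-Cantelli
lemma, for almost every $\lam$ we have $\|W_L(b,\lam)\|\leq b^2$ for all large
$b$. This proves the estimate with $M$ in place of $M_+$, and part (1) shows
that $M=M_+$ almost everywhere.
\end{Proof}

\end{document}
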